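\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Equidistribution of torus packets]{Equidistribution of torus packets for $\GL(n)$ with an almost polynomial rate}
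\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field of degree $n\ge 3$, of any signature and absolute discriminant $D$, whose only subfields are $\Q$ and $K$. Its ideals trace out a packet of compact torus orbits in the space of lattices in $\R^n$. We prove that this packet equidistributes with error $O(D^{-\eta/\log\log D})$ for some $\eta>0$, and that the same bound holds for periods twisted by arbitrary characters of the packet. The result holds for every such $K$ under the generalized Riemann hypothesis. It holds unconditionally whenever $D$ is squarefree and avoids a set with $O(X^\epsilon)$ elements up to $X$. The proof combines an amplifier with an entropy argument at one large split prime, where the main input is the Szemer\'edi--Trotter theorem over a prime field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

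\subsection{Motivation: Duke's theorem in higher rank}

Let $\X:=\PGL_n(\R)/\PGL_n(\Z)$ be the space of homothety classes of lattices in $\R^n$. Let $K$ be a number field of degree $n$, with ring of integers $\mc O$ and absolute discriminant $D$. We identify $K_\infty:=K\otimes\R=\R^{r_1}\times\C^{r_2}$ with $\R^n$, so that $T:=K_\infty^\times/\R^\times$ becomes a maximal torus of $\PGL_n(\R)$. The \emph{packet} of $K$ is
$$Y:=\{[t\mf a] : t\in K_\infty^\times,\ \mf a\text{ a fractional ideal of }K\}\subset\X .$$
It consists of one compact $T$-orbit for each ideal class. It is also a compact abelian group, being a quotient of the idele class group of $K$. We write $\mu$ for its probability Haar measure.

For $n=2$ the packets are the Heegner points and the closed geodesics of a given discriminant, and Duke \cite{Duke} proved that they equidistribute with error $O(D^{-\eta})$. The corresponding problem for $n\ge3$ was taken up by Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV1,ELMV2}. Its quantitative form meets two obstacles. The period of a cusp form over $Y$ is not known to be related to an $L$-value, so even the generalized Riemann hypothesis (GRH) gives no direct bound for it. And measure rigidity, which replaces $L$-functions in \cite{ELMV2}, describes limits without saying how fast they are approached.

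In this paper we obtain the rate $D^{-\eta/\log\log D}$ in every degree $n\ge 3$ and every signature. To our knowledge no rate was available for the individual packets of varying fields in any degree $n\ge3$, even for totally real cubic fields and even under GRH.

\subsection{Earlier results}

\subsubsection*{Quadratic fields}
Linnik's ergodic method \cite{Linnik} gives equidistribution when a small prime splits in $K$, and it can be made quantitative with a logarithmic saving. Ellenberg--Michel--Venkatesh \cite{EMV} recast it in terms of expander graphs. Power savings come from harmonic analysis: see \cite{Duke} for the whole packet and \cite{Ven,MV} for periods twisted by a character.

\subsubsection*{Fields of higher degree}
Linnik's method needs an essentially sharp count of pairs of nearby points of the packet. For $n\ge3$ the counts of \cite{ELMV1} and of Khayutin \cite{Kha} give only a fraction of the maximal entropy. In \cite{ELMV2}, positive entropy and non-escape of mass are deduced from subconvexity for the Dedekind zeta function and combined with the classification of invariant measures \cite{EKL}. This proves equidistribution for totally real cubic fields and, conditionally on subconvexity, for totally real fields of prime degree. Lemke Oliver--Thorner--Zaman \cite{LOTZ} verified the subconvexity condition outside a thin set of fields. These equidistribution theorems have no error term.

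\subsection{Main results}

We call $K$ \emph{primitive} if its only subfields are $\Q$ and $K$. This covers all fields of prime degree and all fields with Galois group $S_n$ or $A_n$. Some condition of this kind is needed, as the packets of fields containing a fixed subfield other than $\Q$ lie in a fixed proper closed subset of $\X$.

The arithmetic input concerns only small primes. Fix a right-invariant Riemannian metric on $\PGL_n(\R)$, and let $B_\rho$ be the open ball of radius $\rho$ about the identity. For $A\ge3$ we say that $K$ is \emph{$A$-regular} if the following two conditions hold.
\begin{enumerate}[(R1)]
\item There is a set $\mc P$ of at least $(\log D)^2$ prime ideals of $\mc O$, whose norms are primes in $[4n^2,(\log D)^A]$, with the following property. If $\nu$ is the law of $t\mf p\in Y$, for $t$ uniform in $T\cap B_1$ and $\mf p$ independent and uniform in $\mc P$, then $|\int\chi\dd\nu|\le 1/2$ for every non-trivial character $\chi$ of $Y$.
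\item Some prime $\ell$ with $(\log D)^{1/3}\le\log\ell\le(\log D)^{2/3}$ splits completely in $K$.
\end{enumerate}
For a function $\varphi$ on $\X$, let $\|\varphi\|_\Lip$ be the sum of its supremum norm and its Lipschitz constant. Integrals over $\X$ refer to the invariant probability measure.

\begin{thm}\label{main}
Let $n\ge3$ and let $K$ be a primitive $A$-regular field of degree $n$. For every $\varphi$ with $\int_\X\varphi=0$ and every character $\chi$ of $Y$, we have
\begin{equation}\label{main-bound}
\int_Y\varphi\,\overline\chi\dd\mu\ \ll\ \|\varphi\|_\Lip\, D^{-\eta/\log\log D},
\end{equation}
where $\eta=1/(70nA)$ and the implied constant depends only on $n$ and $A$.
\end{thm}

The hypothesis is expected to hold for all large $D$, and it provably holds with very few exceptions.

\begin{thm}\label{unconditional}
Let $n\ge3$.
\begin{enumerate}[(a)]
\item Assume GRH for Hecke $L$-functions. Then \eqref{main-bound} holds for every primitive field of degree $n$, with $\eta=1/(210n)$.
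\item Let $\epsilon>0$. Unconditionally, there are $\eta>0$ and a set $\mc E$ of integers, with $\#(\mc E\cap[1,X])\ll_{n,\epsilon}X^\epsilon$, such that \eqref{main-bound} holds for every field of degree $n$ for which $D$ is squarefree and $D\notin\mc E$.
\end{enumerate}
The implied constant in \eqref{main-bound} depends only on $n$ in (a), and on $n$ and $\epsilon$ in (b).
\end{thm}

For comparison, $\gg X^{1/(n-1)}$ squarefree integers up to $X$ occur as absolute discriminants of fields of degree $n$; see \cite{Ked}.

Because the bound is uniform in $\chi$, it also applies to parts of the packet.

\begin{cor}\label{cosets}
Let $K$ and $\eta$ be as in Theorem \ref{main} or Theorem \ref{unconditional}. Let $\mu'$ be the invariant probability measure on a coset of a closed subgroup of $Y$ of finite index $h$. Then for every Lipschitz $\varphi$,
$$\int\varphi\dd\mu'=\int_\X\varphi+O\left(h\,\|\varphi\|_\Lip\, D^{-\eta/\log\log D}\right).$$
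\end{cor}

The case $h=1$ is the equidistribution of the packet. A single compact $T$-orbit is such a coset, with $h$ the class number of $K$.

\begin{rmk}
In Theorem \ref{unconditional}(a), GRH is used only for the unramified Hecke characters of $K$ and for the zeta function of its Galois closure. No $L$-function attached to $\varphi$ appears. The recent preprint \cite{ERH} announces the Riemann hypothesis for Hecke characters of finite order. We do not use it, and (R1) also involves characters of infinite order.
\end{rmk}

\subsection{Sketch of the proof: two ways of revealing a flag}

Suppose that $\int\varphi\dd\mu$ is large. We average the translates of $\varphi$ by the $2^w$ divisors of an ideal $\mf m=\mf p_1\cdots\mf p_w$. The result is a function $F$ on a cover of $\X$ of level $N(\mf m)$. By (R1), $F$ is close to $\int\varphi\dd\mu$ on most of the packet. By the spectral gap of the Hecke operators, the $L^2$-norm of $F$ on the cover is exponentially small in $w$. So most of the packet lies in a set of small volume. Amplification of this kind goes back to Venkatesh \cite{Ven}, and the use of random subset products to Erd\H{o}s--R\'enyi \cite{ER}.

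We rule out this concentration when $N(\mf m)\le D^{1/(5n)}$, which allows $w\asymp\log D/\log\log D$. A point of the packet defines an apartment in the building of $\PGL_n(\Q_\ell)$. Even when the position of the point in the cover is known accurately, this apartment remains uncertain. We attach to each root a number $s_{ij}$ which measures, in units of $\log\ell$, the uncertainty met in crossing a wall of that type. Primitivity of $K$ forces many $s_{ij}$ to be positive.

Crossing three walls of types $12$, $13$ and $23$ reveals a flag in a projective plane over $\F_\ell$. This can be done through either of the two intermediate parabolic subgroups, that is, point first or line first. We find about $\ell^{s_{13}+s_{23}}$ points and $\ell^{s_{12}+s_{13}}$ lines with about $\ell^{s_{12}+s_{13}+s_{23}}$ incidences. By the theorem of Bourgain--Katz--Tao \cite{BKT}, this is possible only if every $s_{ij}$ is as large as it can be. Then $\ell^{n-1-o(1)}$ Hecke neighbours of a typical point of the packet lie near the packet again. A set of small volume cannot have this property.

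The wall argument is a finitary version of the high entropy method of Einsiedler--Katok \cite{EK}. Lemma \ref{product} is the analogue of their product structure, and the incidence theorem replaces their commutator argument. The last step is in the spirit of \cite{EMV}.

\subsection{What remains open}

\begin{enumerate}
\item We do not obtain a power saving. The size of the amplifier is the number of divisors of an ideal of polynomial norm, and this is the source of the factor $\log\log D$.
\item The exponent $\eta$ in Theorem \ref{main} is explicit but the implied constant is not, since we use the Brauer--Siegel theorem and a compactness argument.
\item We treat only maximal orders of primitive fields. In general one expects a rate in terms of the least discriminant of a subfield other than $\Q$.
\end{enumerate}

\subsection{Structure of the paper}

Conventions are collected in \S\ref{sec:notation}, and the local and global facts that we need in \S\ref{sec:local} and \S\ref{sec:global}. In \S\ref{sec:setup} we discretize the packet and show that the resulting information functions are almost constant. The numbers $s_{ij}$ are introduced in \S\ref{sec:positivity} and shown to be maximal in \S\ref{sec:maximality}. From this we deduce non-concentration in \S\ref{sec:nonconc}. Regularity is studied in \S\ref{sec:primes}, which is independent of \S\S\ref{sec:local}--\ref{sec:nonconc}. The amplifier is built in \S\ref{sec:proofs}, where the theorems are proved.

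\section{General Notations}\label{sec:notation}

We fix $n\ge3$ and write $G:=\PGL_n(\R)$ and $\Gamma:=\PGL_n(\Z)$. Quotients of $G$ by lattices carry the quotient metric, in which the ball of radius $\rho$ about $x$ is $B_\rho x$, and the invariant probability measure $\vol$. We have $B_\rho B_{\rho'}\subset B_{\rho+\rho'}$ and $gB_\rho g^{-1}\subset B_{\|\mathrm{Ad}\,g\|\rho}$. For $x\in\X$, we let $\inj(x)$ be the supremum of the $\rho\le1$ for which $g\mapsto gx$ is injective on $B_\rho$. For each signature we fix a Haar measure on $T$.

For a measurable map $Q$ from $Y$ to a finite set, its \emph{information function} and its \emph{entropy} are
$$I_Q(y):=-\log\mu\{y':Q(y')=Q(y)\},\qquad H(Q):=\int I_Q\dd\mu .$$
The fibres of $Q$ are its \emph{atoms}, and $H(Q\mid Q'):=H(Q,Q')-H(Q')$. Recall that $H(Q\mid Q')$ can only decrease when $Q'$ is refined. If $Q$ takes at most $M$ values, then
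\begin{equation}\label{tail}
\mu\{I_Q>\log M+x\}\le e^{-x},\qquad x\ge0 .
\end{equation}

Throughout, $D$ is assumed to be large and $o(1)$ refers to $D\to\infty$. Implied constants may depend on $n$ and $A$.

\section{Local Preliminaries}\label{sec:local}

In this section $\ell$ is any prime.

\subsection{Convex parts of an apartment}\label{sec:convex}

We call an integer matrix $c=(c_{ij})_{i,j\le n}$ \emph{admissible} if
$$c_{ii}=0,\qquad c_{ik}\le c_{ij}+c_{jk}\quad\text{for all }i,j,k .$$
Inequalities between matrices are understood entrywise. Sums and entrywise maxima of admissible matrices are admissible. We put
$$S(c):=\{a\in\Z^n: a_i-a_j\le c_{ij}\text{ for all }i,j\}.$$
This set contains the columns of $c$, and so $c_{ij}=\max_{a\in S(c)}(a_i-a_j)$. For $a\in\Z^n$, the \emph{translate} $c^a$ is the admissible matrix with entries $c_{ij}-a_i+a_j$. We have $S(c^a)=S(c)-a$, and $c^a\ge0$ if and only if $a\in S(c)$.

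For admissible $c\ge0$ let
$$U_c:=\{u\in\GL_n(\Z_\ell): u_{ij}\in\ell^{c_{ij}}\Z_\ell\text{ for all }i,j\}.$$
This is the joint stabilizer of the lattices $\mathrm{diag}(\ell^{a_1},\dots,\ell^{a_n})\Z_\ell^n$ with $a\in S(c)$. Note that $U_c\cap U_{c'}=U_{\max(c,c')}$.

We write $E_{ij}$ for the elementary matrices. For $\emptyset\ne J\subsetneq\{1,\dots,n\}$, we let $e_J\in\Z^n$ be the indicator vector of $J$ and put
$$b_J:=\sum_{i\in J,\ j\notin J}E_{ij},$$
which is admissible.

\subsection{Incidences}

Let $\mathsf P$ be a set of points and $\mathsf L$ a set of lines in the projective plane over $\F_\ell$, and let $\mathsf I$ be the number of incidences between them. Two points lie on one line and two lines meet in one point, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\mathsf I\le|\mathsf P||\mathsf L|^{1/2}+|\mathsf L|,\qquad \mathsf I\le|\mathsf L||\mathsf P|^{1/2}+|\mathsf P| .
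\end{equation}
We also need the following improvement.

\begin{lemma}[Bourgain--Katz--Tao, {\cite[Theorem 6.2]{BKT}}]\label{ST}
For every $0<\alpha<2$ there is $\beta>0$ such that, if $|\mathsf P|,|\mathsf L|\le\ell^\alpha$, then $\mathsf I\ll_\alpha\ell^{3\alpha/2-\beta}$.
\end{lemma}

\subsection{Spherical representations}

Let $\mc T_\ell$ be the Hecke operator which \emph{averages} over the $(\ell^n-1)/(\ell-1)$ sublattices of index $\ell$.

\begin{lemma}\label{local-gap}
The eigenvalue of $\mc T_\ell$ on an infinite-dimensional irreducible unitary spherical representation of $\GL_n(\Q_\ell)$ has absolute value at most $n\ell^{-1/2}$.
\end{lemma}

\begin{proof}
By Tadi\'c's classification \cite{Tadic}, the representation is induced from unramified unitary characters of blocks $\GL_d$ with $d\le n-1$, and from complementary series $\omega|\det|^{\sigma}\times\omega|\det|^{-\sigma}$ of blocks $\GL_{2d}$, with $\omega$ a unitary character and $0<\sigma<1/2$. Its Satake parameters therefore have absolute values between $\ell^{-\theta}$ and $\ell^{\theta}$, where $\theta=\max(n-2,\lfloor n/2\rfloor)/2=(n-2)/2$. The eigenvalue is thus at most $n\ell^{\theta-(n-1)/2}$ in absolute value.
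\end{proof}

\section{Global Preliminaries}\label{sec:global}

\subsection{Size of the packet}

\begin{lemma}\label{packet}
For $y\in Y$, measurable $\Theta\subset T$, $0<\rho\le1$ and $\epsilon>0$, we have
$$\mu(\Theta y)\ll_\epsilon\vol(\Theta)D^{-1/2+\epsilon},\qquad \inj(y)\gg D^{-1/2},\qquad \mu\{\inj<\rho\}\ll_\epsilon\rho D^\epsilon .$$
\end{lemma}

\begin{proof}
The total volume of the $T$-orbits in $Y$ is comparable to the product of the class number and the regulator. This is $\gg_\epsilon D^{1/2-\epsilon}$ by the Brauer--Siegel theorem \cite{Brauer}, which gives the first bound.

Represent $y$ by a lattice $\Lambda=t\mf a$ of covolume one, and let $z=t\alpha$ be a shortest non-zero vector. A reduced basis of $\Lambda$ gives $y=g\Gamma$ with $\|g\|\|g^{-1}\|\ll|z|^{-n}$, so $\inj(y)\gg|z|^n$. The integral ideal $\mf b:=\alpha\mf a^{-1}$ satisfies $\Lambda=z\mf b^{-1}$ and
$$1\le N(\mf b)\asymp|N(z)|\sqrt D\ll|z|^n\sqrt D .$$
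This proves the second bound. If $\inj(y)<\rho$, then $N(\mf b)\ll\rho\sqrt D$, which leaves $O(\rho D^{1/2+\epsilon})$ possibilities for $\mf b$. Moreover $|z|\ll1$ and $|N(z)|\gg D^{-1/2}$, so the class of $z$ lies in a fixed subset of $T$ of volume $O((\log D)^{n-1})$. The third bound now follows from the first.
\end{proof}

\subsection{Level structures}

For squarefree $m$, let $\X_m$ be the space of pairs of lattices $\Lambda\supset\Lambda'$ of index $m$, up to simultaneous homothety. It is a homogeneous space of $G$ which covers $\X$ with degree at most $m^n$. For a prime $p\nmid m$, the operator $\mc T_p$ acts on $L^2(\X_m)$ by averaging over the pairs $(\Lambda'',\Lambda'\cap\Lambda'')$, where $\Lambda''\subset\Lambda$ has index $p$.

\begin{lemma}\label{gap}
On functions of mean zero in $L^2(\X_m)$, the norm of $\mc T_p$ is at most $np^{-1/2}$.
\end{lemma}

\begin{proof}
The space $\X_m$ is the quotient of $\PGL_n(\mathbb A_\Q)/\PGL_n(\Q)$ by the image of a subgroup of $\GL_n(\widehat\Z)$ with surjective determinant. By strong approximation, a function on $\X_m$ whose lift is $\SL_n(\Q_p)$-invariant is constant. So the spectral measure at $p$ of a function of mean zero is carried by infinite-dimensional spherical representations, and Lemma \ref{local-gap} applies.
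\end{proof}

\section{Global Set-up}\label{sec:setup}

From here to the end of \S\ref{sec:nonconc}, the field $K$ is primitive and $A$-regular, and $\ell$ is a prime as in (R2), with $\ell\mc O=\mf l_1\cdots\mf l_n$. For $a\in\Z^n$ we write $\mf l^a:=\prod_i\mf l_i^{a_i}$. Note that
\begin{equation}\label{sizes}
\log\log D=o(\log\ell),\qquad \log\ell=o(\log D).
\end{equation}
We also fix an integral ideal $\mf m$ whose norm $m$ satisfies
\begin{equation}\label{level}
m\text{ is squarefree},\qquad \ell\nmid m,\qquad m\le D^{1/(5n)} .
\end{equation}
A point $y=[\Lambda]\in Y$ lifts to $\tilde y:=(\Lambda,\mf m\Lambda)\in\X_m$.

\subsection{Discretization}

Put $r:=D^{-1/(30n^2)}$. We call $y\in Y$ \emph{thick} if $\inj(y)\ge\sqrt r$, and \emph{thin} otherwise. By Lemma \ref{packet},
\begin{equation}\label{thin}
\mu\{y\text{ is thin}\}\le r^{1/3}.
\end{equation}

Choose a maximal $r$-separated subset of $Y$, for the metric of $\X$, and call its elements \emph{net points}. Comparing volumes, we see that there are $D^{O(1)}$ net points, of which $O(r^{-n^2})$ lie within $r$ of a thick point. We lift each net point to $G$ by means of a reduced basis. For $y\in Y$ we choose measurably one of these lifts $\hat g(y)$, and an element $g(y)$, such that
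$$y=g(y)\Gamma,\qquad g(y)\in B_r\,\hat g(y).$$
The proof of Lemma \ref{packet} shows that $\|g(y)\|\|g(y)^{-1}\|\ll\sqrt D$.

We obtain an embedding $\iota_y:K\to M_n(\Q)$, given by $\iota_y(\alpha):=g(y)^{-1}\alpha g(y)$, which sends $\mc O$ into $M_n(\Z)$. For a fractional ideal $\mf a$ we put
$$L_{\mf a}(y):=\iota_y(\mf a)\Z^n\subset\Q^n,\qquad\text{so that}\quad \mf ay=[g(y)L_{\mf a}(y)].$$
The \emph{label} of $y$ is
$$Z(y):=(\hat g(y),L_{\mf m}(y)).$$
It takes $D^{O(1)}$ values, and $O(r^{-n^2}m^n)=O(D^{7/30})$ values at thick points. By \eqref{thin},
\begin{equation}\label{base-entropy}
H(Z)\le\tfrac14\log D .
\end{equation}

Since $\mc O\otimes\Z_\ell=\Z_\ell^n$, there is a matrix $\xi(y)\in\GL_n(\Z_\ell)$ whose $i$-th column $\xi_i(y)$ is an eigenvector of $\iota_y$ for the embedding $K\to K_{\mf l_i}=\Q_\ell$. It is unique up to diagonal units on the right, and
$$L_{\mf l^a}(y)\otimes\Z_\ell=\bigoplus_i\ell^{a_i}\Z_\ell\,\xi_i(y).$$
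For admissible $c\ge0$ we define
$$Q_c(y):=(Z(y),\ \xi(y)U_c),$$
and write $I_c$ for its information function. By \S\ref{sec:convex}, knowing $Q_c$ is the same as knowing $Z$ and the lattices $L_{\mf l^a}$ for $a\in S(c)$. In particular $Q_0$ is equivalent to $Z$, and $Q_{\max(c,c')}$ is equivalent to $(Q_c,Q_{c'})$.

\subsection{Change of base point}

Let $t\in T\cap B_1$, let $\mf a$ be a fractional ideal, and put $y':=t\mf ay$. There is $\gamma\in\GL_n(\Q)$, unique up to sign, with
$$\gamma\Z^n=L_{\mf a}(y),\qquad g(y')=t\,g(y)\gamma .$$
Then $\iota_{y'}=\gamma^{-1}\iota_y\gamma$, and hence
\begin{equation}\label{transport}
L_{\mf b}(y')=\gamma^{-1}L_{\mf a\mf b}(y)\quad\text{for every }\mf b .
\end{equation}

\begin{lemma}\label{base-point}
Fix $t$, $\mf a$, and the values of $\hat g(y)$ and $L_{\mf a}(y)$. Then the pair $(\hat g(y'),\pm\gamma)$ takes $D^{O(1)}$ values, and it takes $O(1)$ values when $y'$ is thick. These bounds are uniform in $t$ and $\mf a$.
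\end{lemma}

\begin{proof}
The point $y'$ lies within $O(r)$ of the given point $[t\hat g(y)L_{\mf a}(y)]$. If $y'$ is thick, this leaves $O(1)$ choices for its net point. In general there are $D^{O(1)}$ choices.

Now fix $\hat g':=\hat g(y')$ as well. We have $t\hat g(y)\gamma\in B_{O(r)}\hat g'$. So any two possible values $\gamma_1,\gamma_2$ satisfy
$$\gamma_1^{-1}\gamma_2\in\Gamma\cap\hat g'^{-1}B_{O(r)}\hat g' .$$
This set has $D^{O(1)}$ elements, and it is trivial if $y'$ is thick.
\end{proof}

\begin{lemma}\label{translation}
Uniformly for admissible $c\ge0$ and $a\in S(c)$, we have $H(Q_{c^a})=H(Q_c)+O(1)$.
\end{lemma}

\begin{proof}
Let $y'=\mf l^ay$. The value $Q_c(y)$ determines $\hat g(y)$ and $L_{\mf l^a}(y)$. So by Lemma \ref{base-point} and \eqref{thin}, the entropy of $(\hat g(y'),\pm\gamma)$ given $Q_c(y)$ is $O(1+r^{1/3}\log D)=O(1)$. As $\ell\nmid m$, the value $Q_c(y)$ also determines $L_{\mf m\mf l^a}(y)$. By \eqref{transport}, $Q_{c^a}(y')$ is then a function of $Q_c(y)$ and $(\hat g(y'),\pm\gamma)$. Since $y'$ has law $\mu$, we get $H(Q_{c^a})\le H(Q_c)+O(1)$. Applying this to $c^a$ and $-a$ gives the reverse inequality.
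\end{proof}

\subsection{Information is almost constant}

The next proposition lets us pass from entropies to cardinalities.

\begin{prop}\label{constancy}
For fixed admissible $c\ge0$, we have
$$\|I_c-H(Q_c)\|_{L^2(\mu)}\ll_c\log\log D=o(\log\ell).$$
\end{prop}

\begin{proof}
By Parseval's identity and (R1), every real $f\in L^2(\mu)$ satisfies
$$\Big\|f-\int f\dd\mu\Big\|_2^2\le\int\|f(u\,\cdot)-f\|_2^2\dd\nu(u).$$
It therefore suffices to show that $\|I_c(u\,\cdot)-I_c\|_2\ll_c\log\log D$ for $u=t\mf p$, with $t\in T\cap B_1$ and $\mf p\in\mc P$. Let $p:=N(\mf p)$, and note that $p\neq\ell$.

Fix an atom $q$ of $Q_c$, and let $y\in q$ be such that $y':=uy$ is thick. There are at most $p^n$ possibilities for each of $L_{\mf p}(y)$ and $L_{\mf p\mf m}(y)$. By Lemma \ref{base-point} and \eqref{transport}, and because we may take $\xi(y')=\gamma^{-1}\xi(y)$, the point $y'$ lies in one of at most $M=O(p^{2n})$ atoms. Those among these atoms which have measure less than $\mu(q)e^{-x}/M$ have total measure at most $\mu(q)e^{-x}$. Summing over $q$, we obtain
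$$\mu\{y: uy\text{ is thick and }I_c(uy)>I_c(y)+\log M+x\}\le e^{-x}.$$
The same argument applies to $u^{-1}$. Hence, on the set where both $y$ and $uy$ are thick, $I_c(uy)-I_c(y)$ has $L^2$-norm $O(\log M)=O(\log\log D)$.

Finally, $Q_c$ takes $D^{O_c(1)}$ values, so $\|I_c\|_4\ll_c\log D$ by \eqref{tail}. By \eqref{thin} and H\"older's inequality, the remaining set contributes $o(1)$.
\end{proof}

\section{Entropy of the Walls: Positivity}\label{sec:positivity}

In this section and the next we consider a sequence of triples $(K,\ell,\mf m)$ with $D\to\infty$. For fixed $c\ge0$ we have $H(Q_c\mid Z)\le\log[\GL_n(\Z_\ell):U_c]\ll_c\log\ell$. After passing to a subsequence, we may therefore assume that
\begin{equation}\label{limit}
h(c):=\lim\frac{H(Q_c\mid Z)}{\log\ell}
\end{equation}
exists for all admissible $c\ge0$. By Lemma \ref{translation}, $h$ extends uniquely to a translation-invariant function on all admissible matrices.

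This function is non-decreasing. If $c\le c'$ and $c\le c''$, then
\begin{equation}\label{submodular}
h(\max(c',c''))-h(c')\le h(c'')-h(c).
\end{equation}
Indeed, after a translation we have $c\ge0$, and then $H(Q_{c''}\mid Q_{c'})\le H(Q_{c''}\mid Q_c)$.

For $i\ne j$, whenever $c$ and $c+E_{ij}$ are both admissible, we put $\partial_{ij}(c):=h(c+E_{ij})-h(c)$. Taking $c''=c+E_{ij}$ in \eqref{submodular} gives
\begin{equation}\label{monotone}
\partial_{ij}(c')\le\partial_{ij}(c)\qquad\text{if }c\le c'\text{ and }c_{ij}=c'_{ij},
\end{equation}
provided both sides are defined. The \emph{wall entropies} are
$$s_{ij}:=\inf_c\partial_{ij}(c)\ge0 .$$
This section is devoted to the following statement.

\begin{prop}\label{cut}
For every $\emptyset\ne J\subsetneq\{1,\dots,n\}$ there are $i\in J$ and $j\notin J$ with $s_{ij}>0$.
\end{prop}

We begin with a separation property, which is the only place where primitivity is used.

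\begin{lemma}\label{separation}
There is $C=C(n)$ such that, if $\ell^q\ge D^C$, then
$$H(\hat g,L_{\mf l^{qe_J}})\ge(\tfrac12-o(1))\log D .$$
\end{lemma}

\begin{proof}
Let $y_1,y_2$ lie in the same atom. By Minkowski's theorem there is $\theta\in\mc O\setminus\Z$ whose conjugates are $O(\sqrt D)$, and $K=\Q(\theta)$ by primitivity. The integer matrices $M_1:=\iota_{y_1}(\theta)$ and $M_2:=\iota_{y_2}(\theta)$ have entries $O(D)$. Let $\theta_j\in\Z_\ell$ be the image of $\theta$ in $K_{\mf l_j}$, so that $\widetilde K:=\Q(\theta_1,\dots,\theta_n)\subset\Q_\ell$ is a Galois closure of $K$. Put
$$f(x):=\prod_{j\in J}(x-\theta_j),\qquad f^*(x):=\prod_{j\notin J}(x-\theta_j),\qquad V_i:=\bigoplus_{j\notin J}\Z_\ell\,\xi_j(y_i).$$
Our assumption says that $V_1+\ell^q\Z_\ell^n=V_2+\ell^q\Z_\ell^n$. Now $f(M_1)$ maps $\Z_\ell^n$ into $V_1$, while $f^*(M_2)$ annihilates $V_2$. Hence
$$f^*(M_2)f(M_1)\equiv0\pmod{\ell^q}.$$
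The entries of this matrix are algebraic integers of $\widetilde K$, whose norms are $D^{O(1)}$ and divisible by $\ell^q$. For $C$ large they vanish.

It follows that the sum of the eigenspaces with eigenvalues $\theta_j$, $j\notin J$, is the same subspace of $\widetilde K^n$ for $M_1$ and for $M_2$. As these matrices are rational, the same is true for every Galois translate of the complement of $J$, and for every intersection of such translates. For an index $j$, let $\Delta_j$ be the intersection of the translates which contain $j$. The sets $\Delta_j$ are permuted transitively by $\Gal(\widetilde K/\Q)$, and $i\in\Delta_j$ implies $\Delta_i\subset\Delta_j$, hence $\Delta_i=\Delta_j$. So they form a system of blocks of size less than $n$. By primitivity they are singletons. Thus $M_1$ and $M_2$ have the same eigenline for each eigenvalue, and $M_1=M_2$.

Consequently $g(y_2)g(y_1)^{-1}$ commutes with $\theta$, and so lies in $T\cap B_{2r}$. By Lemma \ref{packet}, every atom has measure at most $D^{-1/2+o(1)}$.
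\end{proof}

\begin{proof}[Proof of Proposition \ref{cut}]
Let $N\ge1$, let $c$ be the matrix with all off-diagonal entries equal to $N$, and write $b:=b_J$. For $k\ge0$, the translate of $c+kb$ by $ke_J$ is $c+kb^{\mathsf t}$. The translate of $c+(k+1)b$ by the same vector is $\max(c+kb^{\mathsf t},c+b)$. By Lemma \ref{translation},
$$H(Q_{c+(k+1)b})-H(Q_{c+kb})=H(Q_{c+b}\mid Q_{c+kb^{\mathsf t}})+O(1)\le H(Q_{c+b}\mid Q_c)+O(1).$$
We sum this over $0\le k<q$, where $q:=\lceil C\log D/\log\ell\rceil$. Lemma \ref{separation} gives $H(Q_{c+qb})\ge(\frac12-o(1))\log D$. On the other hand, $H(Q_c)\le(\frac14+o(1))\log D$ by \eqref{base-entropy} and \eqref{sizes}. In the limit we obtain
\begin{equation}\label{cut-bound}
h(c+b)-h(c)\ge\frac1{4C}\qquad\text{for every }N.
\end{equation}

We pass from $c$ to $c+b$ by raising one entry at a time. The intermediate matrices have off-diagonal entries in $\{N,N+1\}$, so they are admissible. Let $c'$ be the one at which the entry $(i,j)$ is raised. Given $\epsilon>0$, choose $c^*$ with $\partial_{ij}(c^*)<s_{ij}+\epsilon$. Translate it by the vector $a$ with $a_j=\lfloor N/2\rfloor$, $a_i=c^*_{ij}-\lceil N/2\rceil$, and all other coordinates zero. The translate has $(i,j)$-entry $N$, and its other entries are at most $N/2+O_{c^*}(1)$. By \eqref{monotone}, $\partial_{ij}(c')<s_{ij}+\epsilon$ for large $N$. So \eqref{cut-bound} yields $\sum_{i\in J,\,j\notin J}s_{ij}\ge1/(4C)$.
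\end{proof}

\section{Entropy of the Walls: Maximality}\label{sec:maximality}

We keep the sequence and the notation of \S\ref{sec:positivity}. We now show that a single Hecke step has full entropy.

\begin{prop}\label{full}
We have $s_{ij}\ge1$ for all $i\ne j$. Moreover, $h(b_{\{1\}})\ge n-1$.
\end{prop}

We state the lemmas for the indices $1,2,3$. They hold for any three distinct indices, by relabelling the primes above $\ell$.

For integers $\alpha,\beta,\gamma\ge0$ with $\gamma\le\alpha+\beta$, and $N\ge\max(\alpha,\beta,\gamma,1)$, let $c^N(\alpha,\beta,\gamma)$ be the matrix with zero diagonal, with
$$c_{12}=\alpha,\qquad c_{23}=\beta,\qquad c_{13}=\gamma,$$
and with all other entries equal to $N$. It is admissible, since for distinct $i,j,k$ the sum $c_{ij}+c_{jk}$ is at least $N$ unless $(i,j,k)=(1,2,3)$.

\begin{lemma}\label{product}
For $\gamma\in\{0,1\}$ and $\alpha+\beta\ge\gamma$, we have
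$$\lim_{N\to\infty}\big[h(c^N(\alpha,\beta,\gamma))-h(c^N(0,0,0))\big]=\alpha s_{12}+\beta s_{23}+\gamma s_{13}.$$
\end{lemma}

\begin{proof}
Let $\epsilon>0$, and choose $c^*$ with $\partial_{12}(c^*)<s_{12}+\epsilon$. Translate it by a vector $a$, where $a_2-a_1$ is chosen to make the $(1,2)$-entry equal to $\alpha$, and $a_3$ is so negative that the $(1,3)$- and $(2,3)$-entries become negative. For large $N$ the translate is at most $c^N(\alpha,\beta,\gamma)$. By \eqref{monotone}, it follows that
$$\partial_{12}(c^N(\alpha,\beta,\gamma))\to s_{12}\qquad(N\to\infty).$$
Taking instead $a_1$ very large, we find in the same way that $\partial_{23}(c^N(\alpha,\beta,\gamma))\to s_{23}$. Also, for $\alpha+\beta\ge1$, the quantity $\partial_{13}(c^N(\alpha,\beta,0))$ is non-increasing in $N$. Let $\sigma(\alpha,\beta)\ge s_{13}$ be its limit.

We can pass from $(\alpha,\beta,0)$ to $(\alpha+1,\beta,1)$ in two orders. Comparing them gives
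$$s_{12}+\sigma(\alpha+1,\beta)=\sigma(\alpha,\beta)+s_{12}.$$
The same holds with $\beta$ in place of $\alpha$, so $\sigma$ is constant. Finally, choose $c^*$ with $\partial_{13}(c^*)<s_{13}+\epsilon$, translated so that $c^*_{13}=0$. It is at most $c^N(\alpha,\beta,0)$ when $\alpha$, $\beta$ and $N$ are large. Hence $\sigma\le s_{13}+\epsilon$, and so $\sigma=s_{13}$. The lemma follows by adding the increments.
\end{proof}

\begin{lemma}\label{configuration}
Let $\epsilon>0$. Far enough along the sequence, there are a set $\mathsf P$ of points and a set $\mathsf L$ of lines in the projective plane over $\F_\ell$ with
$$|\mathsf P|\le\ell^{s_{13}+s_{23}+\epsilon},\qquad|\mathsf L|\le\ell^{s_{12}+s_{13}+\epsilon},\qquad \mathsf I\ge\ell^{s_{12}+s_{13}+s_{23}-\epsilon}.$$
\end{lemma}

\begin{proof}
For $N$ large in terms of $\epsilon$, write $Q_{\alpha\beta\gamma}$, $I_{\alpha\beta\gamma}$ and $U_{\alpha\beta\gamma}$ for the objects attached to $c^N(\alpha,\beta,\gamma)$. Modulo $\ell$, an element $u\in U_{000}$ has no off-diagonal entries other than $u_{12},u_{13},u_{23}$. So $Q_{000}$ determines the span of $\xi_1,\xi_2,\xi_3$ modulo $\ell$. In the corresponding projective plane, consider the incident point and line
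$$\mathsf p(y):=\langle\xi_3(y)\rangle,\qquad\mathsf l(y):=\langle\xi_2(y),\xi_3(y)\rangle .$$
Replacing $\xi$ by $\xi u$ preserves $\mathsf p$ if and only if $u_{13}\equiv u_{23}\equiv0$. It preserves $\mathsf l$ if and only if $u_{12}\equiv u_{13}\equiv0$. Thus, on an atom of $Q_{000}$, the maps $Q_{011}$, $Q_{101}$ and $Q_{111}$ are equivalent to $\mathsf p$, $\mathsf l$ and $(\mathsf p,\mathsf l)$, respectively.

Let $Y'$ be the set of $y$ such that
$$\big|I_{\alpha\beta\gamma}(y)-I_{000}(y)-(\alpha s_{12}+\beta s_{23}+\gamma s_{13})\log\ell\big|\le\tfrac\epsilon2\log\ell$$
for $\alpha\beta\gamma\in\{011,101,111\}$. By Lemma \ref{product} and Proposition \ref{constancy}, $\mu(Y')\to1$. Choose an atom $q$ of $Q_{000}$ with $\mu(q\cap Y')\ge\mu(q)/2>0$, and put $\mathsf P:=\mathsf p(q\cap Y')$ and $\mathsf L:=\mathsf l(q\cap Y')$.

Each element of $\mathsf P$ accounts for a proportion at least $\ell^{-s_{13}-s_{23}-\epsilon/2}$ of $q$. This bounds $|\mathsf P|$, and $|\mathsf L|$ is bounded in the same way. Each flag which occurs on $q\cap Y'$ accounts for a proportion at most $\ell^{-s_{12}-s_{13}-s_{23}+\epsilon/2}$ of $q$. This gives the lower bound for $\mathsf I$.
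\end{proof}

\begin{proof}[Proof of Proposition \ref{full}]
We insert Lemma \ref{configuration} into the first inequality of \eqref{CS}, and let $\ell\to\infty$ and then $\epsilon\to0$. This gives
$$s_{12}+s_{13}+s_{23}\le\max\Big(s_{13}+s_{23}+\frac{s_{12}+s_{13}}2,\ s_{12}+s_{13}\Big).$$
So $s_{23}>0$ implies $s_{13}\ge s_{12}$. The second inequality of \eqref{CS} shows similarly that $s_{12}>0$ implies $s_{13}\ge s_{23}$. Hence, for distinct $i,j,k$,
\begin{equation}\label{transitive}
s_{ij}>0\ \text{ and }\ s_{jk}>0\quad\Longrightarrow\quad s_{ik}\ge\max(s_{ij},s_{jk}).
\end{equation}

By Proposition \ref{cut}, the directed graph of the pairs $(i,j)$ with $s_{ij}>0$ is strongly connected. By \eqref{transitive} it is then complete. Applying \eqref{transitive} to all triples, we get $s_{ij}=s_{ik}=s_{jk}$ for distinct $i,j,k$. As $n\ge3$, all the wall entropies have a common value $s>0$.

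Suppose that $s<1$. We split each of $\mathsf P$ and $\mathsf L$ into $O(\ell^\epsilon)$ parts of size at most $\ell^{2s}$, and apply Lemma \ref{ST} with $\alpha=2s$ to each pair of parts. This gives $\ell^{3s-\epsilon}\ll\ell^{3s+2\epsilon-\beta}$, where $\beta>0$ depends only on $s$. For $\epsilon<\beta/3$ this is a contradiction. So $s\ge1$.

For the last claim, let $c$ be the admissible matrix with entries $1$ below the diagonal and $0$ elsewhere. Raising the entries $(1,2),(1,3),\dots,(1,n)$ in this order keeps it admissible, and leads to $\max(c,b_{\{1\}})$. Since $h(0)=0$, the inequality \eqref{submodular} gives
$$h(b_{\{1\}})\ge h(\max(c,b_{\{1\}}))-h(c)\ge\sum_{j=2}^ns_{1j}\ge n-1 .\qedhere$$
\end{proof}

\section{Non-concentration of the Packet}\label{sec:nonconc}

We return to a single triple $(K,\ell,\mf m)$ as in \S\ref{sec:setup}.

\begin{prop}\label{nonconc}
There is $D_0=D_0(n,A)$ such that the following holds for $D\ge D_0$. If $\Omega\subset\X_m$ is closed and $\vol(\Omega)\le1/\ell$, then
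$$\mu\{y\in Y: B_{4r}\tilde y\subset\Omega\}\le 2/3 .$$
\end{prop}

\begin{proof}
Otherwise there is a sequence of counterexamples with $D\to\infty$, along which we may assume that the limits \eqref{limit} exist. Put $b:=b_{\{1\}}$, so that $Q_b$ is equivalent to $(Z,L_{\mf l_1})$.

Call $y$ \emph{good} if it is thick, $B_{4r}\tilde y\subset\Omega$, and $I_0(y)\le H(Z)+\frac18\log\ell$. Let $\mc Z$ be the set of labels of good points, so that
$$|\mc Z|\le e^{H(Z)}\ell^{1/8}.$$
By \eqref{thin} and Proposition \ref{constancy}, the good points have measure at least $2/3-o(1)$. So $y$ and $\mf l_1y$ are both good on a set of measure at least $1/3-o(1)$. By Propositions \ref{constancy} and \ref{full}, we have
$$I_b(y)\ge H(Z)+(n-1-\tfrac18)\log\ell$$
outside a set of measure $o(1)$. Therefore, at the points $y$ for which $y$ and $\mf l_1y$ are good, the pair $(Z,L_{\mf l_1})$ takes at least
\begin{equation}\label{edges}
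\tfrac14\,e^{H(Z)}\ell^{\,n-1-1/8}\ge\tfrac14\,|\mc Z|\,\ell^{\,n-1-1/4}
\end{equation}
different values.

We identify a label $(\hat g,L)\in\mc Z$ with the point $z=(\hat g\Z^n,\hat gL)\in\X_m$. Then $\tilde y\in B_rZ(y)$ for good $y$. Distinct labels give $r$-separated points: this is clear if the net points differ, and otherwise it follows from thickness. Put
$$W:=\bigcup_{z\in\mc Z}B_{r/2}z,\qquad W':=\bigcup_{z\in\mc Z}B_{3r}z\subset\Omega .$$
The balls in $W$ are embedded and disjoint, so $\vol(W')\ll\vol(W)$.

Let $(z,L')=(Z(y),L_{\mf l_1}(y))$ be one of the pairs counted in \eqref{edges}, with $z=(\hat g,L)$. The Hecke neighbour $(\hat gL',\hat g(L\cap L'))$ of $z$ lies within $r$ of the lift of $\mf l_1y$, and hence within $2r$ of $\mc Z$. So for every $g\in B_{r/2}$, the corresponding neighbour of $gz$ lies in $W'$. Since $\mc T_\ell$ averages over at most $2\ell^{n-1}$ sublattices, \eqref{edges} gives
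$$\langle\mc T_\ell\mathbf 1_{W'},\mathbf 1_W\rangle\gg\ell^{-1/4}\vol(W).$$
On the other hand, by Lemma \ref{gap},
$$\langle\mc T_\ell\mathbf 1_{W'},\mathbf 1_W\rangle\le\vol(W')\vol(W)+n\ell^{-1/2}\sqrt{\vol(W')\vol(W)}\ll\ell^{-1/2}\vol(W).$$
As $\vol(W)>0$ and $\ell\to\infty$, this is a contradiction.
\end{proof}

\section{The Supply of Small Primes}\label{sec:primes}

In this section we verify (R1) and (R2).

\begin{prop}\label{regular}
\leavevmode
\begin{enumerate}[(a)]
\item Under GRH, every field of degree $n$ with $D$ sufficiently large is $3$-regular.
\item For every $\epsilon>0$ there is $A$ such that at most $O_{\epsilon}(X^\epsilon)$ squarefree integers $D\in(X,2X]$ are absolute discriminants of a field of degree $n$ which is not $A$-regular.
\end{enumerate}
\end{prop}

Part (a) is a form of the expansion of class groups under GRH; compare \cite{JMV,BDPW}. Part (b) follows the large sieve method of Linnik and Duke--Kowalski \cite{DK}. Related results for Artin representations are in \cite{LOTZ}.

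A non-trivial character $\chi$ of $Y$ is a Hecke character of $K$ which is unramified at the finite places and trivial on $\R^\times$. In particular $L(s,\chi)$ is entire. By the Riemann--Lebesgue lemma, there is a compact set $\mc C$ of characters of $T$, depending only on the signature, outside of which the average over $T\cap B_1$ has absolute value at most $1/2$. So the bound on characters in (R1) holds as soon as
\begin{equation}\label{R1prime}
\Big|\sum_{\mf p\in\mc P}\chi(\mf p)\Big|\le\frac{|\mc P|}2\qquad\text{for all }\chi\ne1\text{ with }\chi|_T\in\mc C.
\end{equation}

\subsection{Squarefree discriminants}

Suppose that $D$ is squarefree, and let $\widetilde K$ be the Galois closure of $K$. Every non-trivial inertia group in $\Gal(\widetilde K/\Q)\subset S_n$ is generated by a transposition. The inertia groups generate the Galois group, which is transitive, so it is all of $S_n$. In particular $K$ is primitive.

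A \emph{test pair} for $K$ is a pair $(E,\psi)$ of one of two kinds:
\begin{enumerate}[(i)]
\item $E=K$, and $\psi\neq1$ is a character of $Y$ with $\psi|_T\in\mc C$;
\item $E\subset\widetilde K$, and $\psi\ne1$ is a one-dimensional character of $\Gal(\widetilde K/E)$.
\end{enumerate}
We attach to it the representation $\rho:=\mathrm{Ind}_{W_E}^{W_\Q}\psi$ of the Weil group of $\Q$. We put $\lambda(p):=\mathrm{tr}\,\rho(\mathrm{Frob}_p)$ for $p\nmid D$ and $\lambda(p):=0$ for $p\mid D$, and extend $\lambda$ to a multiplicative function supported on squarefree integers. Note that $|\lambda(p)|\le n!$.

\begin{lemma}\label{orthogonal}
Let $\lambda$ and $\lambda'$ come from test pairs for fields with distinct squarefree absolute discriminants $D,D'\le2X$. There is $C=C(n)$ such that, for $N\ge1$,
$$\sum_{d\ge1}\lambda(d)\overline{\lambda'(d)}e^{-d/N}\ll X^CN^{3/4}.$$
\end{lemma}

\begin{proof}
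We first show that $\rho$ and $\rho'$ have no common irreducible constituent $\tau$. We may assume that some prime $p$ divides $D$ but not $D'$. Then $\tau$ is unramified at $p$, so it is trivial on the normal subgroup $\mc N$ of $W_\Q$ generated by inertia at $p$. The group $\mc N$ surjects onto $\Gal(\widetilde K/\Q)=S_n$, so it is transitive on $W_\Q/W_E$, and $\dim\rho^{\mc N}\le1$. Hence $\tau$ is a character, and $\psi=\tau|_{W_E}$.

In case (ii), $\tau$ factors through $S_n$ and is therefore trivial. In case (i), $\psi$ is unramified, and above every rational prime lies an unramified prime of $K$, because $n\ge3$. So $\tau$ is unramified at all primes, and is thus a power of the norm. As $\psi$ is trivial on $\R^\times$, this power is trivial. In both cases $\psi=1$, a contradiction.

It follows that $L(s,\rho\otimes\overline{\rho'})$ is a product of entire Hecke $L$-functions of the fields in $E\otimes E'$. Its analytic conductor is $X^{O(1)}$, so it is $O((X(1+|s|))^{O(1)})$ for $\Re(s)\ge3/4$. The series $\sum_d\lambda(d)\overline{\lambda'(d)}d^{-s}$ is this $L$-function times an Euler product which converges absolutely, and is $O(X)$, for $\Re(s)\ge3/4$. The lemma follows by Mellin inversion and a shift of the contour to $\Re(s)=3/4$.
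\end{proof}

\begin{lemma}\label{large-sieve}
Let $\kappa,\epsilon>0$, and let $A$ be large in terms of $n$ and $\epsilon$. Let $X$ be large and $\frac12(\log X)^A\le x\le\exp\sqrt{\log X}$. Then there are $O_{\kappa,\epsilon}(X^\epsilon)$ squarefree $D\in(X,2X]$ for which some field of degree $n$ and absolute discriminant $D$ has a test pair with
$$\Big|\sum_{x<p\le2x}\lambda(p)\Big|\ge\frac{\kappa x}{\log x}.$$
\end{lemma}

\begin{proof}
Let $R$ be the number of such $D$, and choose one function $\lambda$ for each of them. Let $\mc Q$ be the set of primes in $(x,2x]$. Let $k$ be minimal with $N:=(2x)^k\ge X^{8C}$, so that $N\le X^{8C+1}$ and $k\log x\ll\log X$. Write $\mc Q_k$ for the set of products of $k$ distinct elements of $\mc Q$.

Put $\Sigma_j:=\sum_{p\in\mc Q}\lambda(p)^j$. For $j\ge2$ we have $|\Sigma_j|\le C_1^{j-1}|\Sigma_1|$, with $C_1=C_1(n,\kappa)$. Newton's identity reads
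$$k!\sum_{d\in\mc Q_k}\lambda(d)=\sum_{\sigma\in S_k}\mathrm{sgn}(\sigma)\prod_{\text{cycles }z\text{ of }\sigma}\Sigma_{|z|}.$$
The terms with $\sigma\ne1$ have total size at most
$$|\Sigma_1|^k\Big(\prod_{j<k}\Big(1+\frac{jC_1}{|\Sigma_1|}\Big)-1\Big)=o(|\Sigma_1|^k).$$
So $|\sum_{d\in\mc Q_k}\lambda(d)|\gg|\Sigma_1|^k/k!$. Since $|\mc Q_k|\le|\mc Q|^k/k!$, we obtain
$$\frac1{|\mc Q_k|}\Big|\sum_{d\in\mc Q_k}\lambda(d)\Big|^2\gg\Big(\frac{|\Sigma_1|^2}{k|\mc Q|}\Big)^k\ge\Big(\frac{2x}{(\log X)^2}\Big)^k\ge N^{1-2/A}.$$

Now consider the Gram matrix of the $R$ sequences $\lambda(d)e^{-d/(2N)}$. Its diagonal entries are $O(N(\log N)^{O(1)})$, and by Lemma \ref{orthogonal} its other entries are $O(N^{7/8})$. Its norm is at most its largest absolute row sum. Testing the sequences against $e^{d/(2N)}\mathbf 1_{\mc Q_k}(d)$, we get
$$RN^{1-2/A}\ll N(\log N)^{O(1)}+RN^{7/8}.$$
For $A>16$ this gives $R\ll N^{2/A}(\log N)^{O(1)}$, which is $O(X^\epsilon)$ when $A$ is large.
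\end{proof}

\subsection{Proof of Proposition \ref{regular}}

(a) Under GRH, let $\psi$ be a Hecke character of a field of bounded degree, trivial on the positive reals and of analytic conductor $D^{O(1)}$. Then
$$\sum_{N(\mf p)\le x}\psi(\mf p)\log N(\mf p)=\delta_{\psi=1}\,x+O\big(\sqrt x\log x\log(Dx)\big);$$
see \cite[Theorem 5.15]{IK}. Prime ideals of degree at least two may be omitted from the sum. Let $\mc P$ consist of the prime ideals of degree one with norm in $(\frac12(\log D)^3,(\log D)^3]$. By partial summation, $|\mc P|\gg(\log D)^3/\log\log D$, and the sums in \eqref{R1prime} are $o(|\mc P|)$. This proves (R1). The discriminant of $\widetilde K$ is $D^{O(1)}$, so the same estimate for the trivial character of $\widetilde K$ gives a completely split prime between $\exp\sqrt{\log D}$ and $2\exp\sqrt{\log D}$. This proves (R2).

(b) Let $\kappa$ be small in terms of $n$. We discard the values of $D$ counted in Lemma \ref{large-sieve} for $x_1:=\frac12(\log X)^A$ and for $x_2:=\exp\sqrt{\log X}$. Let $K$ have one of the remaining squarefree absolute discriminants.

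By the lemma of Aramata and Brauer \cite{Brauer}, the regular character of a finite group minus the trivial character is a rational linear combination of characters induced from non-trivial characters of cyclic subgroups. We apply this to $S_n$ and sum over the Frobenius classes of the primes $p\in(x_i,2x_i]$ not dividing $D$. Each induced character comes from a test pair of the second kind. So for $\kappa$ small, at least $x_i/(2\,n!\log x_i)$ of these primes split completely in $K$. For $i=2$ this proves (R2).

Let $\mc P$ consist of the prime ideals of degree one whose norm lies in $(x_1,2x_1]$ and does not divide $D$. By the case $i=1$, we have $|\mc P|\ge x_1/(2\,n!\log x_1)\ge(\log D)^2$. The sums in \eqref{R1prime} come from test pairs of the first kind, so they are less than $\kappa x_1/\log x_1\le|\mc P|/2$. This proves (R1). \qed

\section{Proofs of the Main Results}\label{sec:proofs}

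Let $K$, $\varphi$ and $\chi$ be as in Theorem \ref{main}. We may assume that $\|\varphi\|_\Lip\le1$ and that $D$ is large.

\subsection{The amplifier}

We set
$$w:=\left\lfloor\frac{\log D}{5nA\log\log D}\right\rfloor,\qquad\delta:=(3/4)^{w/4},\qquad \mc M:=\int_Y\varphi\,\overline\chi\dd\mu .$$
Given $u_i=t_i\mf p_i$ for $1\le i\le w$, with $t_i\in T\cap B_1$ and $\mf p_i\in\mc P$, we put $p_i:=N(\mf p_i)$. For $J\subset\{1,\dots,w\}$ we write $u_J$, $t_J$, $\mf p_J$ and $p_J$ for the products over $i\in J$. We define a function on $Y$ by
$$F(y):=2^{-w}\sum_J\overline\chi(u_J)\,\varphi(u_Jy).$$

\begin{lemma}\label{on-packet}
The $u_i$ can be chosen so that the primes $p_i$ are distinct and
$$\|\overline\chi F-\mc M\|_{L^2(\mu)}^2\le2\delta^4 .$$
\end{lemma}

\begin{proof}
Choose the $u_i$ independently, as in the definition of $\nu$. The Fourier coefficient of $\overline\chi F$ at a character $\chi'$ is that of $\varphi\overline\chi$ multiplied by $\prod_i\frac12(1+\chi'(u_i))$. For $\chi'\ne1$, (R1) shows that this product has mean square at most $(3/4)^w=\delta^4$. By Parseval's identity and Markov's inequality, the stated bound holds with probability at least $1/2$. The probability that two of the $p_i$ coincide is at most $nw^2/|\mc P|=o(1)$.
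\end{proof}

We fix such a choice. The ideal $\mf m:=\mf p_1\cdots\mf p_w$ then satisfies \eqref{level}. Define a function on $\X_m$ by
$$\widetilde F(\Lambda,\Lambda'):=2^{-w}\sum_J\overline\chi(u_J)\,\varphi(t_J\Lambda_J),\qquad\Lambda_J:=\Lambda'+p_J\Lambda .$$
Since $\mf m+p_J\mc O=\mf p_J$, we have $\widetilde F(\tilde y)=F(y)$ for $y\in Y$.

\begin{lemma}\label{on-cover}
We have $\|\widetilde F\|_{L^2(\X_m)}^2\le\delta^4$.
\end{lemma}

\begin{proof}
Let $(\Lambda,\Lambda')$ be a random point of $\X_m$, and fix $J$ and $J'$. The lattice $\Lambda_{J\cap J'}$ is distributed according to the invariant measure on $\X$. Given this lattice, $\Lambda_J$ and $\Lambda_{J'}$ are independent uniformly chosen sublattices of it, of indices $p_{J\setminus J'}$ and $p_{J'\setminus J}$. Writing $\varphi_J:=\varphi(t_J\,\cdot)$, we deduce that
$$\int_{\X_m}\varphi_J(\Lambda_J)\overline{\varphi_{J'}(\Lambda_{J'})}=\Big\langle\prod_{i\in J\setminus J'}\mc T_{p_i}\varphi_J,\ \prod_{i\in J'\setminus J}\mc T_{p_i}\varphi_{J'}\Big\rangle_{L^2(\X)} .$$
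As $p_i\ge4n^2$, Lemma \ref{gap} bounds this by $2^{-|J\triangle J'|}$ in absolute value. The average of $2^{-|J\triangle J'|}$ over $J$ and $J'$ is $(3/4)^w$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $\Omega:=\{x\in\X_m:|\widetilde F(x)|\ge\delta\}$. By Lemma \ref{on-cover} and (R2),
$$\vol(\Omega)\le\delta^2\le1/\ell .$$
Suppose that $|\mc M|\ge3\delta$. By Lemma \ref{on-packet}, we have $|F(y)|\ge2\delta$ outside a set of $\mu$-measure at most $2\delta^2=o(1)$.

Since $\|\mathrm{Ad}\,t_J\|\le e^{O(w)}=D^{o(1)}$, the function $\widetilde F$ varies by at most $rD^{o(1)}\le\delta$ on any ball of radius $4r$. Hence $|F(y)|\ge2\delta$ implies $B_{4r}\tilde y\subset\Omega$. This contradicts Proposition \ref{nonconc}. Therefore
$$|\mc M|<3\delta\ll\exp\left(-\frac{\log(4/3)}{20nA}\cdot\frac{\log D}{\log\log D}\right),$$
and the theorem follows because $\log(4/3)/20>1/70$. \qed

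\begin{proof}[Proof of Theorem \ref{unconditional}]
Fields of squarefree discriminant are primitive, as we saw in \S\ref{sec:primes}, and the bound \eqref{main-bound} is trivial for bounded $D$. So both parts follow from Theorem \ref{main} and Proposition \ref{regular}. In part (b) we take for $\mc E$ the union of the exceptional sets over dyadic values of $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cosets}]
Subtracting a constant, we may assume that $\int_\X\varphi=0$. If the coset is $y_0Y_0$, then
$$\int\varphi\dd\mu'=\sum_{\chi|_{Y_0}=1}\chi(y_0)\int_Y\varphi\,\overline\chi\dd\mu .$$
There are $h$ terms, and each is bounded by \eqref{main-bound}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDPW} K.~de Boer, L.~Ducas, A.~Pellet-Mary, and B.~Wesolowski. Random self-reducibility of Ideal-SVP via Arakelov random walks. In \emph{Advances in Cryptology, CRYPTO 2020}. Springer, 2020.

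\bibitem{BKT} J.~Bourgain, N.~Katz, and T.~Tao. A sum-product estimate in finite fields, and applications. \emph{Geom. Funct. Anal.}, 14:27--57, 2004.

\bibitem{Brauer} R.~Brauer. On the zeta-functions of algebraic number fields. \emph{Amer. J. Math.}, 69:243--250, 1947.

\bibitem{Duke} W.~Duke. Hyperbolic distribution problems and half-integral weight Maass forms. \emph{Invent. Math.}, 92:73--90, 1988.

\bibitem{DK} W.~Duke and E.~Kowalski. A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations. \emph{Invent. Math.}, 139:1--39, 2000.

\bibitem{EK} M.~Einsiedler and A.~Katok. Invariant measures on $G/\Gamma$ for split simple Lie groups. \emph{Comm. Pure Appl. Math.}, 56:1184--1221, 2003.

\bibitem{EKL} M.~Einsiedler, A.~Katok, and E.~Lindenstrauss. Invariant measures and the set of exceptions to Littlewood's conjecture. \emph{Ann. of Math. (2)}, 164:513--560, 2006.

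\bibitem{ELMV1} M.~Einsiedler, E.~Lindenstrauss, P.~Michel, and A.~Venkatesh. Distribution of periodic torus orbits on homogeneous spaces. \emph{Duke Math. J.}, 148:119--174, 2009.

\bibitem{ELMV2} M.~Einsiedler, E.~Lindenstrauss, P.~Michel, and A.~Venkatesh. Distribution of periodic torus orbits and Duke's theorem for cubic fields. \emph{Ann. of Math. (2)}, 173:815--885, 2011.

\bibitem{EMV} J.~S. Ellenberg, P.~Michel, and A.~Venkatesh. Linnik's ergodic method and the distribution of integer points on spheres. In \emph{Automorphic representations and $L$-functions}. Tata Inst. Fund. Res., 2013.

\bibitem{ER} P.~Erd\H{o}s and A.~R\'enyi. Probabilistic methods in group theory. \emph{J. Analyse Math.}, 14:127--138, 1965.

\bibitem{IK} H.~Iwaniec and E.~Kowalski. \emph{Analytic number theory}. Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{JMV} D.~Jao, S.~D. Miller, and R.~Venkatesan. Expander graphs based on GRH with an application to elliptic curve cryptography. \emph{J. Number Theory}, 129:1491--1504, 2009.

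\bibitem{Ked} K.~S. Kedlaya. A construction of polynomials with squarefree discriminants. \emph{Proc. Amer. Math. Soc.}, 140:3025--3033, 2012.

\bibitem{Kha} I.~Khayutin. Arithmetic of double torus quotients and the distribution of periodic torus orbits. \emph{Duke Math. J.}, 168:2365--2432, 2019.

\bibitem{LOTZ} R.~J. Lemke~Oliver, J.~Thorner, and A.~Zaman. An approximate form of Artin's holomorphy conjecture and non-vanishing of $L$-functions. \emph{Invent. Math.}, 235:893--971, 2024.

\bibitem{Linnik} Yu.~V. Linnik. \emph{Ergodic properties of algebraic fields}. Springer, 1968.

\bibitem{MV} P.~Michel and A.~Venkatesh. The subconvexity problem for $\GL_2$. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 111:171--271, 2010.

\bibitem{Tadic} M.~Tadi\'c. Spherical unitary dual of general linear group over non-Archimedean local field. \emph{Ann. Inst. Fourier}, 36(2):47--55, 1986.

\bibitem{Ven} A.~Venkatesh. Sparse equidistribution problems, period bounds and subconvexity. \emph{Ann. of Math. (2)}, 172:989--1094, 2010.

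\bibitem{ERH} Two alternative proofs of Artin holomorphy and the extended Riemann hypothesis, with applications. Preprint, arXiv:2612.28560, 2026.

\end{thebibliography}

\end{document}
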